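\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}_L}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\uh}{u_{\mathsf h}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\mathsf{d}}
\DeclareMathOperator{\dv}{div}

\title[The LSW theory from a phase-field model]{Derivation of the Lifshitz--Slyozov--Wagner theory from a phase-field model with random, overlapping droplets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Lifshitz--Slyozov--Wagner (LSW) theory of Ostwald ripening from a phase-field model in which droplets are free to deform, move, merge and vanish. The initial state is a union of $N$ possibly overlapping balls in a three-dimensional torus, with random centres and random radii of finite mean volume. We let $N$ tend to infinity, and the volume fraction and the width of the interfaces tend to zero, with no relation between the three parameters. On every bounded time interval the solution is then asymptotically a union of balls with fixed centres, whose radii obey the LSW law with kinetic drag. The diffusion-limited law of Lifshitz and Slyozov is obtained when the drag vanishes slowly.
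\end{abstract}
\maketitle

\section{Introduction}

This paper is about the system
\begin{equation}\label{pf}
\begin{cases}
\beta\eps\,\partial_t\phi=\eps\Delta\phi-\frac1\eps W'(\phi)+u\,\psi'(\phi),\\
\Delta u=\partial_t\psi(\phi)
\end{cases}
\qquad\text{in }(0,\infty)\times\T ,
\end{equation}
where $\T=(\R/L\mathbb Z)^3$, $\psi(\phi)=3\phi^2-2\phi^3$ and $W=\frac12(\psi')^2$. The region where $\phi\approx1$ consists of droplets of one phase inside another, $u$ is the chemical potential, $\eps$ is the width of the interfaces and $\beta>0$ is a kinetic coefficient. This is the quasi-stationary form of the phase-field system studied by Soner \cite{Soner}. Its formal limit as $\eps\to0$ is the Mullins--Sekerka problem with kinetic undercooling. There $u$ is harmonic away from the interface, the normal velocity $V$ is the jump of the normal derivative of $u$, and on the interface $u$ equals the sum of the principal curvatures plus $\beta V$.

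We start from $N$ balls with radii of order one, and assume that their number density $n=N/L^3$ is small. The theory of Lifshitz and Slyozov \cite{LS} and of Wagner \cite{Wagner} predicts that the droplets stay round, do not move, and interact only through a number $\uh(t)$. Each radius should follow
\begin{equation}\label{lsw.intro}
\dot r=\frac{1}{r+\beta}\Bigl(\uh(t)-\frac2r\Bigr)
\end{equation}
until it vanishes, where $\uh$ is determined by the conservation of the total volume. Small droplets thus dissolve and feed the large ones.

We prove this prediction, on every bounded time interval, as $N\to\infty$, $n\to0$ and $\eps\to0$. The main point is that nothing is postulated about the shapes, the positions or the topology of the droplets at positive times. Moreover, the three parameters are unrelated. One may send $\eps$ to zero first, and $L$ may be smaller or arbitrarily larger than the screening length $n^{-1/2}$. The radii are unbounded, with a law $\nu_0$ of bounded density, and the only condition on the tail is
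\begin{equation}\label{moment}
\int a^3\,\nu_0(da)<\infty .
\end{equation}
This condition is minimal. The integral is the conserved quantity of the limit problem, and if it is infinite, balls with Poisson centres cover the whole space \cite{MR}. For independent centres, about $Nn$ pairs of droplets overlap initially, and this number diverges in large systems. We show that these clusters have no effect on the limit, however they evolve.

The proof needs $\beta>0$. We reach the law \eqref{lsw.intro} with $\beta=0$ along sequences $\beta_N$ that vanish slowly (Corollary \ref{c.zero}). We do not treat the Mullins--Sekerka problem without drag, or the Cahn--Hilliard equation.

\bigskip

At a fixed time, $u$ solves an elliptic problem in a domain with many small holes. When $L\sim n^{-1/2}$, this is the regime of the ``strange term'' of Cioranescu and Murat \cite{CM}. Giunti, H\"ofer and Vel\'azquez \cite{GHV} homogenized the static problem for random, overlapping holes under the minimal moment condition on the radii; see \cite{GH,Sato} for later developments. The introduction of \cite{GHV} also discusses the dynamical problem in which the holes are driven by the solution. That is the problem considered here.

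The LSW theory was first derived by Niethammer \cite{N}. Niethammer and Otto \cite{NO} analysed systems of the size of the screening length. Niethammer and Vel\'azquez \cite{NV1,NV2} treated much larger systems and random centres. Models with kinetic drag are studied in \cite{AKY,DNP}. These derivations start from reduced models, in which the droplets are required to be balls with fixed centres. For the unconstrained Mullins--Sekerka problem, Alikakos and Fusco \cite{AF} showed that a fixed number of small, well-separated droplets stay almost round, and obtained the equations for their radii. To our knowledge, the limit $N\to\infty$ has not been carried out before for a model in which the interfaces evolve freely.

Our main tool is a relative energy of the kind introduced by Fischer, Laux and Simon \cite{FLS} for the Allen--Cahn equation. The diffusion field causes a difficulty, because $\nabla u$ jumps across the true interface and not across the comparison sphere. We handle it with a mollified height function, an idea of Fischer and Hensel \cite{FH}; see also the weak--strong uniqueness theorem for the Mullins--Sekerka problem in \cite{FHLS}. We split the dissipation into two halves, as in the approach of De Giorgi and of Sandier and Serfaty \cite{SS} to gradient flows. The Lagrangian treatment of the limit equation follows Niethammer and Pego \cite{NP}.

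\subsection{Main ideas and organisation of the paper}
A single relative energy for all the droplets does not seem to suffice. Its growth rate blows up when a droplet vanishes, and droplets vanish at all times. We therefore use two estimates with very different constants.

The first estimate is local. An isolated droplet of radius between $\rho$ and $2/\rho$ stays round and obeys \eqref{lsw.intro}, with $\uh$ replaced by the average of $u$ around it. The constants depend badly on $\rho$, but all the errors vanish as $N\to\infty$.

The second estimate is global. As in \cite{GHV}, we put the clusters and the very large droplets into a bad set. Here the bad set also grows in time. It receives each droplet that shrinks to radius $\rho$, and each mesoscopic cell in which the potential has strayed too far from $\uh$. We never describe the bad set, but only estimate its surface energy together with the deviation of the potential from $\uh$. The resulting Gronwall inequality has constants independent of $\rho$, and a source that vanishes with $\rho$.

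Section \ref{s.setting} contains the assumptions and the results. In Section \ref{s.proof} we state the local estimate and deduce the theorem from it. Section \ref{s.local} proves the local estimate. Section \ref{s.aux} collects facts on the limit equation and on random configurations. The appendix shows that \eqref{pf} has global solutions.

\section{Setting and main result}\label{s.setting}

We fix $\beta>0$ and a probability measure $\nu_0$ on $(0,\infty)$ that has a bounded density and satisfies \eqref{moment}. The parameters $L$ and $\eps$ depend on $N$, and we assume that
\[
n=N/L^3\to0,\qquad \eps\to0\qquad\text{as }N\to\infty .
\]
Given centres $x_1,\dots,x_N\in\T$ and radii $a_1,\dots,a_N>0$, the initial datum is
\begin{equation}\label{data}
\phi_0=\max_{i}\phi^i,\qquad \phi^i(x)=\Bigl(1+\exp\frac{6(|x-x_i|-a_i)}{\eps}\Bigr)^{-1}.
\end{equation}
It describes the union of the balls $B_{a_i}(x_i)$ with the optimal transition profile. By Lemma \ref{l.exist}, \eqref{pf} has a unique global solution, and $0<\phi<1$. We write $\psi=\psi(\phi)$, $\psi'=\psi'(\phi)$ and
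\[
e=\frac\eps2|\nabla\phi|^2+\frac{(\psi')^2}{2\eps},\qquad j=|\nabla u|^2+\beta\eps|\partial_t\phi|^2 .
\]
The equations give
\begin{equation}\label{energy}
\frac{d}{dt}\int_{\T}e=-\int_{\T}j,\qquad \frac{d}{dt}\int_{\T}\psi=0 .
\end{equation}

We use two intermediate scales,
\[
\ell=n^{-3/10},\qquad \Lambda=L/\lceil Ln^{2/5}\rceil ,
\]
and divide $\T$ into cubes $P$ of side $\Lambda$, called cells. With $N_\Lambda=n\Lambda^3$, we have
\begin{equation}\label{scales}
\Lambda/\ell\to\infty,\qquad N_\Lambda\to\infty,\qquad n\ell^3\to0,\qquad \Lambda^2\le n^{1/10}\ell^3 .
\end{equation}
An index $i$ is \emph{isolated} if $|x_i-x_k|>2\ell+a_k$ for all $k\ne i$. We make the following assumptions as $N\to\infty$.
\begin{itemize}
\item[(A1)] $\frac1N\sum_i a_i^3\to\int a^3\,d\nu_0$.
\item[(A2)] The bounded Lipschitz distance between $N_\Lambda^{-1}\sum_{x_i\in P}\delta_{a_i}$ and $\nu_0$, averaged over the cells $P$, tends to zero.
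\item[(A3)] All but $o(N)$ indices are isolated.
\end{itemize}

To state the limit problem, let
\[
Z(r)=\frac{r^3}3+\frac{\beta r^2}2,\qquad q(r,U)=\frac{4\pi r(rU-2)}{r+\beta}.
\]
Let $R$ be the inverse of $Z$ on $[0,\infty)$, extended by zero to negative arguments. The LSW system for $\uh(t)$ and $r(t,a)=R(z(t,a))$ is
\begin{equation}\label{lsw}
\partial_tz=R(z)\,\uh-2,\qquad z(0,a)=Z(a),\qquad \int q\bigl(r(t,a),\uh(t)\bigr)\,\nu_0(da)=0 .
\end{equation}
The first equation is \eqref{lsw.intro} while $r>0$. Since $\partial_t(\frac{4\pi}3r^3)=q(r,\uh)$, the last one says that $\int r^3d\nu_0$ is conserved. By Lemma \ref{l.lsw}, there is a unique solution with $\uh\ge0$ locally bounded. The size distribution at time $t$ is the image of $\nu_0$ under $r(t,\cdot)$.

\begin{thm}\label{t.main}
Assume {\rm(A1)--(A3)}. Let $(\phi,u)$ solve \eqref{pf} with initial datum \eqref{data}, and set $r_i(t)=r(t,a_i)$. Then for every $T>0$, as $N\to\infty$,
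\begin{gather}
\sup_{t\le T}\frac1N\int_{\T}\Bigl|\psi(\phi(t))-\sum_{i=1}^N\1_{B_{r_i(t)}(x_i)}\Bigr|\to0,\label{conv.shape}\\
\sup_{t\le T}\Bigl|\frac1N\int_{\T}e(t)-4\pi\int r(t,a)^2\,\nu_0(da)\Bigr|\to0,\label{conv.energy}\\
\frac1{L^3}\int_0^T\!\!\int_{\T}\min\bigl\{|u-\uh|^2,1\bigr\}\to0.\label{conv.u}
\end{gather}
If the configurations are random and {\rm(A1)--(A3)} hold in probability, then these limits hold in probability.
\end{thm}

For $\beta=0$ we read $q(r,U)=4\pi(rU-2)\1_{r>0}$. Then \eqref{lsw} is the classical diffusion-limited LSW system.

\begin{cor}\label{c.zero}
Assume {\rm(A1)--(A3)} and let $T>0$. There is a sequence $\beta_N\to0$ such that the solutions of \eqref{pf} with $\beta=\beta_N$ satisfy \eqref{conv.shape}, where $r$ now solves \eqref{lsw} with $\beta=0$. The same holds in probability for random configurations.
\end{cor}

\subsection{Some examples of configurations}\label{s.examples}
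Let the radii be independent with law $\nu_0$, and independent of the centres. By Lemma \ref{l.random}, (A1)--(A3) hold in probability in both of the following cases.
\begin{itemize}
\item[(a)] \emph{Periodic centres.} $N$ is the cube of an integer, and the $x_i$ form a cubic lattice of spacing $n^{-1/3}$.
\item[(b)] \emph{Independent centres.} The $x_i$ are independent and uniform on $\T$. They form a Poisson process conditioned to have $N$ points.
\end{itemize}

\section{Proof of Theorem \ref{t.main}}\label{s.proof}

We first state the local estimate. Take a point of $\T$ as the origin, and let
\[
\eta(x)=\min\Bigl\{1,\frac{2\log(\ell/|x|)}{\log\ell}\Bigr\}_+ .
\]
Thus $\eta=1$ on $B_{\sqrt\ell}$, $\eta=0$ outside $B_\ell$, and $|\nabla\eta|\le2/(|x|\log\ell)$. We define the following functions of time:
\begin{gather*}
\frac{4\pi}3\hat r^3=\int\eta\psi,\qquad Q=\int\eta\,\partial_t\psi=4\pi\hat r^2\frac{d\hat r}{dt},\qquad D=\int\eta j,\\
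U=\frac1{|B_\ell|}\int_{B_\ell}u,\qquad H=1+U^2+\int_{B_\ell}(e+j).
\end{gather*}

\begin{lem}\label{l.local}
Let $0<\rho<1$, $\eps\le1$ and $16\rho^{-2}\le\ell<L/2$. With a constant $C$ depending only on $\beta$,
\begin{equation}\label{local.energy}
\Bigl|\frac d{dt}\int\eta e+D-UQ\Bigr|\le\frac{CH}{\log\ell}.
\end{equation}
Moreover, at the times when $\rho\le\hat r\le2/\rho$, there is a quantity $\E\ge0$ with the following properties. It is continuous in time, differentiable for $t>0$, and
\begin{equation}\label{E.upper}
\E\le\int\eta e-4\pi\hat r^2+C_\rho\|\eta\psi-\1_{B_{\hat r}}\|_{L^1}.
\end{equation}
Whenever $\E\le1$,
\begin{gather}
\Bigl|\int\eta e-4\pi\hat r^2\Bigr|+\|\eta\psi-\1_{B_{\hat r}}\|_{L^1}^2\le C_\rho\E,\label{E.lower}\\
\frac{d\E}{dt}+\frac1{C_\rho}|Q-q(\hat r,U)|^2\le C_\rho H\Bigl(\E+\eps+\frac1{\log\ell}\Bigr).\label{E.gronwall}
\end{gather}
The constant $C_\rho$ depends only on $\beta$ and $\rho$.
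\end{lem}

\begin{proof}[Proof of Theorem \ref{t.main}]
The statement for random configurations follows from the deterministic one by passing to almost surely convergent subsequences.

We fix a small $\rho>0$ and take $N$ large depending on $\rho$. Constants $C$ depend only on $T$, $\beta$ and $\nu_0$. We write $\delta(\rho)$ for positive quantities that are independent of $N$ and vanish as $\rho\to0$. Terms $o(1)$ vanish as $N\to\infty$ for fixed $\rho$, uniformly in time and over all droplets and cells. A subscript $i$ on $\eta,\hat r,Q,D,U,H,\E$ means that the origin is taken at $x_i$.

By (A1) and (A2), the empirical measure of the radii converges weakly to $\nu_0$, and $a^3$ is uniformly integrable with respect to it.

\medskip
\emph{Step 1. Good droplets and good cells.}
The profile in \eqref{data} satisfies $\eps|\nabla\phi^i|=\psi'(\phi^i)$ almost everywhere. In polar coordinates one finds that $\phi^i$ has energy at most $4\pi a_i^2+C\eps^2$, and that $\|\psi(\phi^i)-\1_{B_{a_i}(x_i)}\|_{L^1}\le C\eps(1+a_i^2)$. Hence
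\begin{equation}\label{initial}
\int_{\T}e(0)\le4\pi\sum_ia_i^2+o(N),\qquad\int_{\T}\psi(\phi_0)\le\frac{4\pi}3\sum_ia_i^3+o(N),
\end{equation}
and \eqref{energy} gives
\begin{equation}\label{apriori}
\int_0^T\!\!\int_{\T}(e+j)\le CN .
\end{equation}

The balls $B_\ell(x_i)$ around isolated centres are pairwise disjoint. On such a ball, $\phi^k\le\exp(-6\ell/\eps)$ for all $k\ne i$. Therefore, by \eqref{E.upper}, every isolated $i$ with $a_i\in I_\rho:=[2\rho,1/\rho]$ satisfies
\[
\hat r_i(0)=a_i+o(1),\qquad\E_i(0)=o(1).
\]
Let $U_P$ be the average of $u$ over the cell $P$, and let $P(i)$ be the cell containing $x_i$. We apply Jensen's inequality, and then Poincar\'e's inequality on the cubes $3P$, to get
\[
\sum_{i\text{ isolated}}|U_i-U_{P(i)}|^2\le\frac{C\Lambda^2}{\ell^3}\int_{\T}|\nabla u|^2 .
\]
Choose $K_N\to\infty$ so slowly that $\exp(K_N^2)\,(\E_i(0)+\eps+1/\log\ell)=o(1)$ for the indices above. By \eqref{scales}, \eqref{apriori} and Chebyshev's inequality, all but $o(N)$ isolated indices satisfy
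\begin{equation}\label{good}
\int_0^T\!\!\int_{B_\ell(x_i)}(e+j)\le K_N,\qquad\int_0^T|U_i-U_{P(i)}|^2\le n^{1/20}.
\end{equation}

For a cell $P$, let $\nu_P=N_\Lambda^{-1}\sum\delta_{a_i}$, where the sum runs over the isolated $i$ with $x_i\in P$, $a_i\in I_\rho$ and \eqref{good}. Recall that $\nu_0$ has no atoms. By (A2) and (A3), all but a fraction $o(1)$ of the cells have $\nu_P$ within distance $o(1)$ of the restriction of $\nu_0$ to $I_\rho$. We call these cells \emph{good}, and we call the droplets counted in their measures $\nu_P$ good. At most $N\delta(\rho)$ droplets are not good. From now on $P$ denotes a good cell, and $\sum_{i\in P}$ runs over its good droplets.

\medskip
\emph{Step 2. Active droplets.}
Let $\alpha\in(0,1]$ and $M\ge1$. They will be fixed later, independently of $\rho$. Set
\[
A_P(t)=\int_0^t|U_P-\uh|,\qquad Y_P(t)=\int_0^t|U_P-\uh|^2 .
\]
We \emph{stop} the cell $P$ at the first time $\tau_P$ at which
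\begin{equation}\label{stop}
\alpha^{-2}A_P^2+M^{-1}Y_P=1,
\end{equation}
and keep $A_P$ and $Y_P$ constant afterwards. A good droplet $i$ is \emph{active} at time $t$ if $t<\tau_{P(i)}$ and $\hat r_i>\rho$ on $[0,t]$.

Consider an initial time interval on which $i$ is active, $\E_i\le1$ and $\hat r_i\le2/\rho$. On it, $\int H_i\le K_N+CM$. Gronwall's inequality in \eqref{E.gronwall}, the choice of $K_N$ and \eqref{good} give
\begin{equation}\label{active}
\sup\E_i=o(1),\qquad\int|Q_i-q(\hat r_i,U_{P(i)})|^2dt=o(1).
\end{equation}
We have $\frac d{dt}\hat r_i^2=Q_i/(2\pi\hat r_i)$, $q(r,U)/(2\pi r)\le2|U|$ and $A_P\le1$. It follows that
\begin{equation}\label{r.bound}
\hat r_i\le a_i+C,
\end{equation}
with $C$ independent of $\alpha$ and $M$. For small $\rho$ the two provisional bounds are thus never attained. Hence \eqref{active} and \eqref{r.bound} hold as long as $i$ is active.

From now on we put $\hat r_i=0$ whenever $i$ is not active, including when it is not good. For a good droplet, let $\hat z_i=Z(\hat r_i)$ while it is active. If it reaches the radius $\rho$ at a time $t_i<\tau_{P(i)}$, let $\hat z_i=-2(t-t_i)$ afterwards. Then $\hat r_i=R(\hat z_i)$ before $\tau_{P(i)}$. The function $\hat z_i$ jumps at most once, by $Z(\rho)\le C\rho^2$. So \eqref{active} gives
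\[
\Bigl|\hat z_i(t)-Z(a_i)-\int_0^t\bigl(R(\hat z_i)U_{P(i)}-2\bigr)\Bigr|\le C\rho^2 .
\]
By Lemma \ref{l.ode}(iii), for $i\in P$ and $t<\tau_P$,
\begin{equation}\label{compare}
|z(t,a_i)-\hat z_i|\le C(1+a_i)(A_P+\rho^2),\qquad|r_i-\hat r_i|\le\frac{C(1+a_i)(A_P+\rho^2)}{(|z(t,a_i)|+\rho^2)^{1/2}}.
\end{equation}

\medskip
\emph{Step 3. Averaging over a cell.}
Let $m(r)=\partial_Uq=4\pi r^2/(r+\beta)$. The limit problem conserves volume, and $z$ stays negative once it has crossed zero. So there are $z_0>0$ and a compact interval $I\subset(0,\infty)$ such that $\nu_0(I)>0$ and $z\ge2z_0$ on $[0,T]\times I$. We fix $\alpha$ so small that, for small $\rho$, \eqref{compare} gives $\hat z_i\ge z_0$ whenever $a_i\in I$. Then
\begin{equation}\label{coercive}
\sum_{i\in P}m(\hat r_i)\ge m_0N_\Lambda\qquad\text{for }t<\tau_P,
\end{equation}
where $m_0=\frac12\nu_0(I)\,m(R(z_0))$.

The functions $a\mapsto(1+a)(|z(t,a)|+\rho^2)^{-1/2}$ and $a\mapsto q(r(t,a),\uh(t))$, with $t\in[0,T]$, are bounded and equicontinuous on $I_\rho$. Up to $o(1)$, we may therefore integrate them against $\nu_0$ over $I_\rho$ instead of against $\nu_P$. By Lemma \ref{l.ode}(ii), the first integral is at most $Ck(t)$, where $k(t)=1+|\log t|$. By \eqref{lsw} and the bound $|q(r(t,a),\uh)|\le C(1+a)$, the second is at most $\delta(\rho)$ in modulus. Since $q(\cdot,\uh)$ is Lipschitz, \eqref{compare} yields
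\[
\Bigl|\sum_{i\in P}q(\hat r_i,\uh)\Bigr|\le CN_\Lambda k(t)\bigl(A_P+\delta(\rho)\bigr).
\]
Now $q(r,U_P)=q(r,\uh)+m(r)(U_P-\uh)$ and $A_P^2\le TY_P$. With \eqref{coercive} and Young's inequality we obtain, for $t<\tau_P$,
\begin{equation}\label{cell}
(U_P-\uh)\sum_{i\in P}q(\hat r_i,U_P)\ge N_\Lambda\Bigl(\frac{m_0}2|U_P-\uh|^2-Ck^2\bigl(Y_P+\delta(\rho)\bigr)\Bigr).
\end{equation}

\medskip
\emph{Step 4. The energy of the bad set.}
Define
\[
\eta_0=1-\sum_{i\text{ active}}\eta_i\ge0,\qquad G=\int\eta_0e,\qquad D_0=\int\eta_0j,\qquad Q_0=\int\eta_0\,\partial_t\psi,
\]
and let $Y=N_\Lambda\sum_PY_P$. By \eqref{initial} and \eqref{E.lower}, $G(0)\le N\delta(\rho)$.

By \eqref{energy}, $Q_0=-\sum_{i\text{ active}}Q_i$. Between the times at which the active set changes, \eqref{energy} and \eqref{local.energy} give
\[
\frac{dG}{dt}=-D_0+\uh Q_0-\sum_{i\text{ active}}(U_i-\uh)Q_i+\text{error}.
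\]
The error has norm $o(N)$ in $L^1(0,T)$. The Cauchy--Schwarz inequality gives $Q_0^2\le2GD_0/\beta$, so that
\[
-D_0+\uh Q_0\le CG .
\]
By \eqref{good}, \eqref{stop} and \eqref{active}, replacing $(U_i-\uh)Q_i$ by $(U_{P(i)}-\uh)\,q(\hat r_i,U_{P(i)})$ costs another $o(N)$ in $L^1(0,T)$. After this replacement \eqref{cell} applies, since $q(0,\cdot)=0$.

It remains to count the jumps of $G$. A droplet that reaches the radius $\rho$ adds $4\pi\rho^2+o(1)$. By \eqref{E.lower} and \eqref{r.bound}, a cell that is stopped adds at most $C_1N_\Lambda$, where $C_1$ is independent of $\rho$ and $M$. If $S(t)$ is the number of cells stopped by time $t$, we arrive at
\begin{equation}\label{global}
G(t)+\frac{m_0}2Y(t)\le N\delta(\rho)+C_1N_\Lambda S(t)+C\int_0^tk^2\,(G+Y).
\end{equation}

To absorb $S$, let $\sigma>0$ and split the integral $A_P(t)$ at the time $(t-\sigma)_+$. Since $Y_P$ is nondecreasing,
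\[
A_P(t)^2\le2\sigma Y_P(t)+2T\,Y_P\bigl((t-\sigma)_+\bigr)\le2\sigma Y_P(t)+\frac{2T}\sigma\int_0^tY_P .
\]
Summing \eqref{stop} over the stopped cells, we get
\begin{equation}\label{S}
N_\Lambda S(t)\le\Bigl(\frac1M+\frac{2\sigma}{\alpha^2}\Bigr)Y(t)+\frac{2T}{\sigma\alpha^2}\int_0^tY .
\end{equation}
We fix $M$ and $\sigma$ such that $C_1(M^{-1}+2\sigma\alpha^{-2})\le m_0/4$. As $k^2$ is integrable, \eqref{global}, \eqref{S} and Gronwall's inequality give
\begin{equation}\label{final}
\sup_{t\le T}G(t)+Y(T)+N_\Lambda S(T)\le N\delta(\rho).
\end{equation}

\medskip
\emph{Step 5. Conclusion.}
Let $t\le T$. By \eqref{final}, at most $N\delta(\rho)$ droplets fail to be good or lie in a stopped cell. For these we use $r_i\le a_i+C$ and the uniform integrability of $a^3$. For the others we use the first bound in \eqref{compare}, together with $\sum_P\sum_{i\in P}(1+a_i)A_P\le C\sqrt{NY}$. This gives
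\begin{equation}\label{radii}
\sum_{i=1}^N\bigl(|r_i^2-\hat r_i^2|+|r_i^3-\hat r_i^3|\bigr)\le N\delta(\rho).
\end{equation}
For $p=2,3$ we also have $\frac1N\sum_ir_i^p\to\int r(t,a)^pd\nu_0$, uniformly in $t$. Since $\int e=G+4\pi\sum_i\hat r_i^2+o(N)$, we obtain \eqref{conv.energy} by letting $N\to\infty$ and then $\rho\to0$.

Both \eqref{pf} and \eqref{lsw} conserve volume. So \eqref{initial} and \eqref{radii} give
\[
\int\eta_0\psi=\int\psi(\phi_0)-\frac{4\pi}3\sum_i\hat r_i^3\le N\delta(\rho).
\]
For active $i$, \eqref{E.lower} and \eqref{active} show that $\eta_i\psi$ is within $o(1)$ of $\1_{B_{\hat r_i}(x_i)}$ in $L^1$. Together with \eqref{radii}, this proves \eqref{conv.shape}.

Finally, Poincar\'e's inequality and \eqref{apriori} give $L^{-3}\sum_P\int_0^T\!\int_P|u-U_P|^2\le Cn\Lambda^2\to0$. By \eqref{final}, the good cells that are never stopped fill all but a fraction $\delta(\rho)$ of $\T$. Over these cells, $\sum_P(\Lambda/L)^3\int_0^T|U_P-\uh|^2\le Y(T)/N\le\delta(\rho)$. This proves \eqref{conv.u}.
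\end{proof}

\section{Stability of one droplet (Proof of Lemma \ref{l.local})}\label{s.local}

In this section we write $r=\hat r$, $\chi=\1_{B_r}$, $w=u-U$ and $x=s\omega$, with $s=|x|$ and $\omega\in S^2$. The tangential part of the gradient is denoted by $\nabla^\tau$. We will use the Hardy--Poincar\'e inequality
\begin{equation}\label{hardy}
\int_{B_\ell}\frac{w^2}{s^2}\le C\int_{B_\ell}|\nabla u|^2 .
\end{equation}
The two equations in \eqref{pf} give
\[
\frac d{dt}\int\eta e=-D+UQ-\int w\nabla u\cdot\nabla\eta-\eps\int\partial_t\phi\,\nabla\phi\cdot\nabla\eta .
\]
So \eqref{local.energy} follows from \eqref{hardy} and the bound on $\nabla\eta$.

From now on $\rho\le r\le2/\rho$, and the constants in $C$, $O(\cdot)$ and $\lesssim$ depend on $\beta$ and $\rho$. Note that $\eta=1$ on $B_{2r}$.

\subsection{The relative energy}
Fix $\gamma\in C_c^\infty((\frac12,2))$ with $0\le\gamma\le1$, $\gamma(1)=1$ and $1-\gamma(y)\gtrsim\min\{(y-1)^2,1\}$. Fix also a smooth nondecreasing function $\vartheta$ that equals $y-1$ near $y=1$ and is constant on each side of $[\frac12,2]$. Below, $\gamma$ and $\vartheta$ are evaluated at $s/r$. We set $\xi=\gamma\omega$ and
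\[
\E=\int(\eta e+\xi\cdot\nabla\psi)+\int(\eta\psi-\chi)\vartheta .
\]
Let $\dd=\min\{|s-r|,1\}$ and
\[
\zeta=e+\partial_s\psi=\frac\eps2|\nabla^\tau\phi|^2+\frac12\Bigl(\sqrt\eps\,\partial_s\phi+\frac{\psi'}{\sqrt\eps}\Bigr)^2 .
\]
Then $0\le\zeta\le2e$ and
\begin{equation}\label{discrepancy}
\Bigl|e-\frac{(\psi')^2}\eps\Bigr|+\bigl|e-\eps|\partial_s\phi|^2\bigr|\lesssim\sqrt{e\zeta}.
\end{equation}
The first integrand in $\E$ equals $\eta((1-\gamma)e+\gamma\zeta)$, and the second equals $|\eta\psi-\chi||\vartheta|$. Hence $\E\ge0$ and
\begin{equation}\label{coerc}
\int\eta\zeta+\int\eta\,\dd^2e+\int|\eta\psi-\chi|\,\dd\lesssim\E .
\end{equation}

The radius $r$ was chosen so that $\int(\eta\psi-\chi)=0$. This removes the errors of order $\sqrt\E$ in the following sense. For a radial function $g$,
\begin{equation}\label{I0}
\int(\eta\psi-\chi)g=O(\E)\qquad\text{if }|g-g(r)|\lesssim\dd .
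\end{equation}
Now let $g$ be radial, bounded, and bounded in $C^2([r/2,2r])$. We apply \eqref{I0} to $\dv(g\xi)$, and use that the first integrand in $\E$ is nonnegative. This gives
\begin{equation}\label{I1}
-\int g\,\xi\cdot\nabla\psi=4\pi r^2g(r)+O(\E),\qquad\int\eta ge=4\pi r^2g(r)+O(\E).
\end{equation}
An integration by parts also gives a second formula for $\E$:
\begin{equation}\label{E.second}
\E=\int\eta e-4\pi r^2+\int(\eta\psi-\chi)F,\qquad F=\vartheta+\frac2r-\dv\xi .
\end{equation}
The function $F$ is smooth in $(s,r)$ and vanishes for $s=r$. Both $F$ and $\partial_rF$ are bounded and Lipschitz in $s$.

Inequality \eqref{E.upper} follows from \eqref{E.second}. Assume from now on that $\E\le1$. By \eqref{coerc}, $\|\eta\psi-\chi\|_{L^1}\lesssim\sigma+\E/\sigma$ for $0<\sigma\le1$. Together with \eqref{I1} for $g=1$, this proves \eqref{E.lower}.

\subsection{Two test fields adapted to the interface}
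For a sharp sphere, the fields in the next lemma would be $\Phi=\min\{1,r/s\}$ and $J=r^2s^{-2}\omega\1_{s>r}$. We need their energies up to errors that are linear in $\E$. Put $\E'=\E+\eps$.

\begin{lem}\label{l.fields}
There are a Lipschitz function $\Phi$ and a vector field $J$ on $\R^3$ such that
\begin{gather}
0\le\Phi\le\min\Bigl\{1,\frac{2r}s\Bigr\},\qquad\int|\nabla\Phi|^2\le4\pi r+C\E',\qquad\int\eta(1-\Phi)e\lesssim\E',\label{Phi}\\
\dv J=-\xi\cdot\nabla\psi,\qquad|J|\lesssim s^{-2},\qquad\int|J|^2\le4\pi r^3+C\E .\label{J}
\end{gather}
\end{lem}

\begin{proof}
We work along rays. Let $I=[r/2,2r]$ and $b(\omega)=\int_I\zeta(s\omega)\,ds$. By \eqref{coerc}, $\|b\|_{L^1(S^2)}\lesssim\E$. Since $0\le\psi\le1$, on each ray
\begin{equation}\label{ray}
\int_I(\partial_s\psi)_+\,ds\le b,\qquad\int_I(\partial_s\psi)_-\,ds\le1+b,\qquad\int_Ie\,ds\le1+b .
\end{equation}

\emph{Step 1. The field $J$.} Let $J=s^{-2}\Gamma\omega$, where
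\[
\Gamma(s,\omega)=-\int_0^s\gamma(\sigma/r)\,\sigma^2\,\partial_s\psi(\sigma\omega)\,d\sigma .
\]
Then $\dv J=-\xi\cdot\nabla\psi$, and $\Gamma=0$ for $s\le r/2$. An integration by parts shows that $|\Gamma|\lesssim1$. If $b\le1$, then \eqref{ray} and the Cauchy--Schwarz inequality give $\Gamma^2\le\int_0^s\gamma^2\sigma^4(\partial_s\psi)_-\,d\sigma+Cb$. By Fubini's theorem,
\[
\int_0^\infty\frac{\Gamma^2}{s^2}\,ds\le-\int_I\gamma^2s^3\,\partial_s\psi\,ds+Cb .
\]
This also holds if $b>1$, because both integrals are bounded. We integrate over $\omega$ and apply \eqref{I1} with $g=\gamma s$. This gives \eqref{J}.

\emph{Step 2. A height function.} Let $h(\omega)=r/2+\int_I\psi(s\omega)\,ds\in I$. By \eqref{I0} with $g=s^{-2}\1_I$,
\begin{equation}\label{h.mean}
\int_{S^2}h=4\pi r+O(\E).
\end{equation}
By \eqref{ray}, $|\nabla h|\lesssim\int_I\psi'|\nabla^\tau\phi|\,ds\lesssim\sqrt{b(1+b)}\le\sqrt b+b$. We claim that
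\begin{equation}\label{h.tail}
\int_h^{2r}\psi\,ds=\int_{r/2}^h(1-\psi)\,ds\lesssim b+\eps .
\end{equation}
The equality is the definition of $h$, and the bound is trivial if $b\ge\frac14$. Let $b<\frac14$. If $\psi(h\omega)\le\frac12$, then \eqref{ray} gives $\psi\le\frac34$ on $[h,2r]$. There $\psi\lesssim(\psi')^2\le2\eps e$, and the bound follows from \eqref{ray}. If $\psi(h\omega)>\frac12$, then $\psi\ge\frac14$ on $[r/2,h]$, and we argue in the same way with $1-\psi$.

Let $\mathsf P_\sigma$ be the heat semigroup on $S^2$. We use the standard bounds
\[
|\nabla\mathsf P_\sigma f|\le\mathsf P_\sigma|\nabla f|,\qquad\|\mathsf P_\sigma f\|_{L^2}\lesssim\sigma^{-1/2}\|f\|_{L^1},\qquad\|\mathsf P_\sigma f-f\|_{L^1}\lesssim\sqrt\sigma\,\|\nabla f\|_{L^1}
\]
for $0<\sigma\le2$. The function $\tilde h=\mathsf P_{\E'}h$ takes values in $I$ and has the same mean as $h$. Moreover,
\begin{equation}\label{h.moll}
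\|\nabla\tilde h\|_{L^2}\lesssim\|\sqrt b\|_{L^2}+\frac{\|b\|_{L^1}}{\sqrt{\E'}}\lesssim\sqrt{\E'},\qquad\|\tilde h-h\|_{L^1}\lesssim\E' .
\end{equation}

\emph{Step 3. The function $\Phi$.} Let $\Phi=\min\{1,\tilde h(\omega)/s\}$. By \eqref{h.mean} and \eqref{h.moll},
\[
\int|\nabla\Phi|^2=\int_{S^2}\Bigl(\tilde h+\frac{|\nabla\tilde h|^2}{\tilde h}\Bigr)\le4\pi r+C\E' .
\]
By \eqref{coerc}, the region $s\notin I$ contributes $O(\E)$ to $\int\eta(1-\Phi)e$. For $s\in I$ we have $1-\Phi\lesssim(s-\tilde h)_+$. Writing $e=\zeta-\partial_s\psi$ and integrating by parts,
\[
\int_I(s-\tilde h)_+\,e\,ds\le Cb+\int_{\tilde h}^{2r}\psi\,ds\lesssim b+\eps+|h-\tilde h| ,
\]
where we used \eqref{h.tail}. Integrating over $\omega$ completes the proof of \eqref{Phi}.
\end{proof}

\subsection{Proof of \eqref{E.gronwall}}
Set
\[
\kappa=U-\frac2r,\qquad\lambda=\frac\kappa{r+\beta},\qquad\mathcal D=\eps\int\eta\Bigl(\partial_t\phi-\frac{\lambda\psi'}\eps\Bigr)^2,\qquad\mathcal R=H\Bigl(\E'+\frac1{\log\ell}\Bigr).
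\]
Then $q(r,U)=4\pi r^2\lambda$ and $\kappa^2+\lambda^2\lesssim H$. We bound one half of $D$ from below with each of the two equations in \eqref{pf}.

\emph{Step 1. The diffusion equation.} Let $\theta=r/(r+\beta)$. Since $\partial_t\psi=\Delta u$,
\[
Q=\theta\int\eta\Phi\,\Delta u+\int\eta(1-\theta\Phi)\psi'\,\partial_t\phi .
\]
We multiply by $\kappa$, integrate by parts, and use $\|\Phi\nabla\eta\|_{L^2}\lesssim1/\log\ell$. This gives
\[
\kappa Q=-r\lambda\int\eta\nabla u\cdot\nabla\Phi+\beta\eps\int\eta\,v\,\partial_t\phi+O(\mathcal R),\qquad v=\frac{\lambda\psi'}\eps\Bigl(1+\frac r\beta(1-\Phi)\Bigr).
\]
By the last bound in \eqref{Phi},
\[
\eps\int\eta v^2\le\lambda^2\int\eta\frac{(\psi')^2}\eps+C\mathcal R,\qquad\eps\int\eta\Bigl(v-\frac{\lambda\psi'}\eps\Bigr)^2\lesssim\mathcal R .
\]
We apply Young's inequality to the first integral in $\kappa Q$. In the second we use the identity $2v\,\partial_t\phi=(\partial_t\phi)^2+v^2-(\partial_t\phi-v)^2$. With \eqref{Phi} we obtain
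\begin{equation}\label{half1}
\kappa Q\le\frac D2-\frac\beta4\mathcal D+\frac{\lambda^2}2\Bigl(4\pi r^3+\beta\int\eta\frac{(\psi')^2}\eps\Bigr)+C\mathcal R .
\end{equation}

\emph{Step 2. The Gibbs--Thomson relation.} We test the first equation in \eqref{pf} with $\xi\cdot\nabla\phi$ and get
\begin{equation}\label{variation}
\int\bigl(e\,\dv\xi-\eps\nabla\phi\cdot\nabla\xi\,\nabla\phi\bigr)=-\int u\,\xi\cdot\nabla\psi+\beta\eps\int\partial_t\phi\,\xi\cdot\nabla\phi .
\end{equation}
The integrand on the left equals
\[
\frac{2\gamma}s\,e+(\partial_s\gamma)\bigl(e-\eps|\partial_s\phi|^2\bigr)-\frac\gamma s\,\eps|\nabla^\tau\phi|^2 .
\]
Since $\gamma'(1)=0$, we have $|\partial_s\gamma|\lesssim\dd$. By \eqref{discrepancy}, \eqref{coerc} and \eqref{I1}, the left-hand side of \eqref{variation} is therefore $8\pi r+O(\E)$. On the right we write $u=U+w$, and use \eqref{I1} and \eqref{J}. The result is
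\[
4\pi r^2\kappa=\int\nabla(\eta w)\cdot J-\beta\eps\int\partial_t\phi\,\xi\cdot\nabla\phi+O\bigl((1+|U|)\E\bigr).
\]
By \eqref{hardy} and \eqref{J}, $|\int w\nabla\eta\cdot J|\lesssim\sqrt H/\log\ell$. We multiply by $\lambda$, and use Young's inequality and \eqref{J}:
\begin{equation}\label{half2}
4\pi r^2(r+\beta)\lambda^2\le\frac D2+\frac{\lambda^2}2\Bigl(4\pi r^3+\beta\int\eta\,\eps|\nabla\phi|^2\Bigr)+C\mathcal R .
\end{equation}

The integrals in \eqref{half1} and \eqref{half2} are each known only up to $O(\sqrt\E)$, but their sum is $2\int\eta e=8\pi r^2+O(\E)$. When we add the two inequalities, the terms in $\lambda^2$ therefore cancel up to $O(\mathcal R)$:
\begin{equation}\label{key}
-D+\kappa Q\le-\frac\beta4\mathcal D+C\mathcal R .
\end{equation}

\emph{Step 3. Conclusion.} We differentiate \eqref{E.second}. Since $F=0$ on $\partial B_r$, \eqref{local.energy} gives
\[
\frac{d\E}{dt}=-D+\kappa Q+\int\eta F\psi'\,\partial_t\phi+\dot r\int(\eta\psi-\chi)\,\partial_rF+O(\mathcal R).
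\]
We have $|\dot r|\lesssim|Q|\lesssim\sqrt D$, so the last integral term is $O(\mathcal R)$ by \eqref{I0}. Next, $|F|\lesssim\dd$. By \eqref{discrepancy}, \eqref{coerc} and \eqref{I1}, both $\int\eta F^2(\psi')^2/\eps$ and $\int\eta F(\psi')^2/\eps$ are $O(\E)$. Hence
\[
\Bigl|\int\eta F\psi'\,\partial_t\phi\Bigr|\lesssim\sqrt{\E\mathcal D}+|\lambda|\E .
\]
With \eqref{key} and Young's inequality, this gives $\frac{d\E}{dt}+\frac\beta8\mathcal D\le C\mathcal R$. Finally,
\[
Q-q(r,U)=\int\eta\psi'\Bigl(\partial_t\phi-\frac{\lambda\psi'}\eps\Bigr)+\lambda\Bigl(\int\eta\frac{(\psi')^2}\eps-4\pi r^2\Bigr)=O\bigl(\sqrt{\mathcal D}+|\lambda|\sqrt\E\bigr).
\]
This proves \eqref{E.gronwall} and completes the proof of Lemma \ref{l.local}.\qed

\section{Auxiliary results}\label{s.aux}

\begin{lem}\label{l.ode}
Let $\uh$ be measurable with $0\le\uh\le K$ on $[0,T]$. The initial value problem for $z$ in \eqref{lsw} has a unique solution, which is continuous in $(t,a)$. With constants depending on $K,T,\beta,\nu_0$, the following hold.
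\begin{itemize}
\item[(i)] $r(t,a)^2\le a^2+2\int_0^t\uh$ and $\int_0^T|z(t,a)|^{-1/2}dt\le C$.
\item[(ii)] $\int(1+a)|z(t,a)|^{-1/2}\,\nu_0(da)\le C(1+|\log t|)$.
\item[(iii)] Let $\hat z$ be bounded and $U$ integrable on $[0,t]$. Assume that $R(\hat z)\le a+C'$, and that $|\hat z(t')-Z(a)-\int_0^{t'}(R(\hat z)U-2)|\le\sigma$ for all $t'\le t$. If $\Delta\ge\sigma+(1+a)\int_0^t|U-\uh|$, then at time $t$
\[
|z-\hat z|\le C\Delta,\qquad|R(z)-R(\hat z)|\le\frac{C\Delta}{(|z|+\Delta)^{1/2}},
\]
where $C$ also depends on $C'$.
\end{itemize}
\end{lem}

\begin{proof}
A solution exists by Carath\'eodory's theorem, and the first bound in (i) follows from \eqref{lsw.intro}. There is $z_1>0$ such that $\partial_tz\le-1$ whenever $z\le z_1$. So $z$ spends a time at most $2y$ in $[-y,y]$ for each $y\le z_1$. This gives the second bound in (i).

We have $0\le R'(z)\le Cz^{-1/2}$ for $z>0$. Distinguishing whether or not $|z-\hat z|\le|z|/2$, we get
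\[
|R(z)-R(\hat z)|\le\frac{C|z-\hat z|}{(|z|+|z-\hat z|)^{1/2}} .
\]
Hence $|z-\hat z|(t')\le C\Delta+C\int_0^{t'}|z|^{-1/2}|z-\hat z|$. Gronwall's inequality and (i) give (iii). Uniqueness and continuity in $a$ follow.

Since $R$ is nondecreasing and $\uh\ge0$, the difference of two solutions does not decrease in modulus. Let $a_*=a_*(t)$ be the value with $z(t,a_*)=0$. Then
\[
|z(t,a)|\ge|Z(a)-Z(a_*)|\ge\frac\beta2|a^2-a_*^2|,\qquad\min\{t,z_1\}\le Z(a_*)\le2t .
\]
As $\nu_0$ has a bounded density, the integral in (ii) is at most $C(1+\log_+(1/a_*))$. This proves (ii).
\end{proof}

\begin{lem}\label{l.lsw}
System \eqref{lsw} has a unique global solution with $\uh\ge0$ locally bounded. On each interval $[0,T]$, the bound on $\uh$ is uniform in $\beta\in(0,1]$.
\end{lem}

\begin{proof}
The constraint in \eqref{lsw} is the fixed point equation
\[
\uh=2\int\frac r{r+\beta}\,d\nu_0\Big/\int\frac{r^2}{r+\beta}\,d\nu_0 .
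\]
Both integrands are Lipschitz in $r$, and the first is at most $1$. Let two bounded functions $\uh,\uh'\ge0$ agree up to time $t_0$. By Lemma \ref{l.ode}, the corresponding radii satisfy
\[
\int|r-r'|\,d\nu_0\le C(1+|\log t|)\int_{t_0}^t|\uh-\uh'| .
\]
So the contraction principle in $L^\infty$ gives a unique solution, which continues as long as the denominator is bounded below.

Suppose that $\nu_0$ has unbounded support. Since $z\ge Z(a)-2T$, we have $r\ge1$ on a fixed set of positive measure, and the denominator is bounded below. Suppose instead that $\nu_0$ is supported in $[0,a_+]$. Then $r^2\le r_+^2:=a_+^2+2\int_0^t\uh$. By conservation of volume, the denominator is at least $\int a^3d\nu_0/(r_+^2+\beta r_+)$. Hence $\uh\le C(1+\int_0^t\uh)$, and Gronwall's inequality applies. In both cases the constants are uniform for $\beta\le1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.zero}]
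We first check that \eqref{lsw} with $\beta=0$ has at most one solution with $\uh\ge0$ bounded. This is known \cite{NP}, and under our assumptions the proof is short. Now $|R(z)-R(z')|\le C|z-z'||z|^{-2/3}$, and $\int_0^T|z|^{-2/3}dt\le C$. For two solutions, let $\Delta(t)=\int_0^t|\uh-\uh'|$. As in Lemma \ref{l.ode}, we get
\[
|z-z'|\le C(1+a)\Delta,\qquad|z(t,a)|\ge\tfrac13|a^3-a_*^3|,\qquad a_*\ge t^{1/3}/C .
\]
It follows that $\int|r-r'|\,d\nu_0\le C\Delta/a_*$ and $|a_*-a_*'|\le C\Delta/a_*^2$. The constraint reads $\uh\int r\,d\nu_0=2\nu_0((a_*,\infty))$. So $\dot\Delta\le Ct^{-2/3}\Delta$, and $\Delta=0$.

Now let $\beta\to0$ in \eqref{lsw}. By Lemma \ref{l.lsw}, a subsequence of the functions $\uh$ converges weakly-$*$ in $L^\infty(0,T)$. For each $a$, the functions $z(\cdot,a)$ are uniformly Lipschitz. They therefore converge uniformly to the unique solution of the limiting differential equation. By dominated convergence the limit conserves $\int r^3d\nu_0$, so it solves \eqref{lsw} with $\beta=0$. Denoting the radii by $r^{(\beta)}$ and $r^{(0)}$, uniqueness gives
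\[
\lim_{\beta\to0}\int\sup_{t\le T}\bigl|r^{(\beta)}(t,a)^3-r^{(0)}(t,a)^3\bigr|\,\nu_0(da)=0 .
\]
For fixed $\beta$, the empirical average of the same integrand converges to this integral as $N\to\infty$. We apply Theorem \ref{t.main} with $\beta=1/k$ for each $k\in\mathbb N$, and conclude by a diagonal argument.
\end{proof}

\begin{lem}\label{l.random}
In cases {\rm(a)} and {\rm(b)} of Subsection \ref{s.examples}, {\rm(A1)--(A3)} hold in probability.
\end{lem}

\begin{proof}
(A1) is the law of large numbers. The number of centres in a cell is $N_\Lambda(1+o(1))$ in $L^1$, and $N_\Lambda\to\infty$. So the expected distance in (A2) tends to zero uniformly over the cells, again by the law of large numbers. In both cases, the expected number of $k\ne i$ with $|x_i-x_k|\le s$ is at most $Cns^3$. The probability that $i$ is not isolated is therefore at most $Cn\int(2\ell+a)^3d\nu_0$. This tends to zero by \eqref{moment} and \eqref{scales}, and Markov's inequality gives (A3).
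\end{proof}

\section{Appendix}

\subsection*{Global solutions of the phase-field system}
Here $\eps$, $\beta$ and $L$ are fixed.

\begin{lem}\label{l.exist}
Let $\phi_0$ be Lipschitz with $0<\phi_0<1$. Then \eqref{pf} has a unique solution with $\phi\in C([0,\infty);W^{1,4}(\T))$ that is smooth for $t>0$. It satisfies $0<\phi<1$ and \eqref{energy}.
\end{lem}

\begin{proof}
Put $V=(\psi')^2/(\beta\eps)$ and $p=u-\psi/\beta$. Given the first equation in \eqref{pf}, the second is equivalent to
\begin{equation}\label{p.eq}
-\Delta p+Vp=\frac{\psi''(\phi)|\nabla\phi|^2}\beta+\frac{\psi'W'(\phi)}{\beta\eps^2}-\frac{V\psi}\beta .
\end{equation}
If $V\not\equiv0$, the operator $-\Delta+V$ is invertible from $H^2$ to $L^2$. So $\phi\mapsto u$ is locally Lipschitz from $W^{1,4}$ to $L^\infty$ near such $\phi$. The system is thus a semilinear heat equation in $W^{1,4}$. It has a unique local solution, which is smooth for $t>0$ by parabolic and elliptic regularity. The nonlinearity is a bounded multiple of $\phi(1-\phi)$, so the maximum principle gives $0<\phi<1$. The identities \eqref{energy} follow by integration by parts.

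By \eqref{energy}, $\phi$ is bounded in $H^1$, and $\int\psi$ is a constant in $(0,L^3)$. An $H^1$ function with values in $\{0,1\}$ is constant. By compactness, $\int V$ is therefore bounded below, and $-\Delta+V$ is uniformly invertible. The right-hand side of \eqref{p.eq} is bounded in $L^1\subset H^{-2}$. By duality, $u$ is bounded in $L^2$, uniformly in time. The heat semigroup maps $L^2$ to $W^{1,4}$ with norm $O(t^{-7/8})$ for small $t$. So Duhamel's formula bounds $\phi$ in $W^{1,4}$ on bounded time intervals, and the solution is global.
\end{proof}

\end{document}
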